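\documentclass[10pt,letterpaper,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\m}{\mathcal}
\newcommand{\Zee}{\mathbb{Z}}
\newcommand{\Cee}{\mathbb{C}}
\newcommand{\Ree}{\mathbb{R}}
\newcommand{\vol}{{\rm vol}}

\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}

\title{Heterotic Theta Functions and Ricci-Flat K3 Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent On every Ricci-flat K3 surface we evaluate the Green's function integral which gives the least energy of a B-field sourced by an anti-self-dual harmonic form. It equals the one-loop $F^4$ coupling of the heterotic string on a three-torus, a theta lift of $\eta^{-24}$. We then express the five-point coupling of the heterotic string on a two-torus, with all sixteen Wilson lines, as a rational function of the Weierstrass data of the dual elliptic K3 surface.
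\end{abstract}

\section{Introduction}

A vacuum of the heterotic string on a torus $T^d$ is made of three pieces:
\begin{enumerate}
\item a flat metric,
\item a flat connection with group $(E_8\times E_8)\rtimes\Zee_2$ or ${\rm Spin}(32)/\Zee_2$,
\item a B-field.
\end{enumerate}
Together they determine a positive $d$-plane in the real span of the even unimodular lattice of signature $(d,d+16)$ \cite{narain}. String duality \cite{witten} \cite{vafa} predicts that the same theory is described by:
\begin{enumerate}
\item a Ricci-flat metric on a K3 surface, if $d=3$,
\item an elliptic K3 surface with a section, if $d=2$.
\end{enumerate}
For $d=2$, Clingher \cite{clingher} identified the classical heterotic moduli space with the $\Cee^*$-fibration that carries the Kac-Moody character $\Theta/\eta^{16}$, and Clingher and Morgan \cite{cm} compared it with the moduli of elliptic K3 surfaces. Explicit forms of the correspondence are found in \cite{chm} and \cite{sakai}, for instance.

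The duality asserts much more than an identification of moduli spaces. Heterotic amplitudes, which are built from theta functions, should be computable from the geometry of the K3 surface. The basic example is the quartic gauge coupling. So far it has been compared with K3 geometry on special loci. Kiritsis, Obers and Pioline \cite{kop} treated the flat orbifolds $T^4/\Zee_2$. Lerche, Stieberger and Warner \cite{ls} \cite{lsw} treated families of elliptic fibrations with constant $j$-invariant. Lerche and Stieberger found that for $d=2$ the coupling is governed by a holomorphic quintic form, and they asked how such a form can be attached to a K3 surface. In general there are two obstacles. The Ricci-flat metric has been made explicit only near degenerate limits (see \cite{flxy}), and the monodromies of the $24$ singular fibers do not commute.

In this paper we carry out both comparisons on the whole moduli space.

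Let $X$ be a K3 surface with a Ricci-flat K\"ahler metric of volume $V$. Let $\alpha$ be an anti-self-dual harmonic two-form, so that $\alpha\wedge\alpha=-|\alpha|^2\vol$, and put $\|\alpha\|^2=\int_X|\alpha|^2$. The anomaly equation for an abelian gauge field of curvature $\alpha$, with a uniform background charge, is $dH=\alpha\wedge\alpha+V^{-1}\|\alpha\|^2\vol$. The least value of $\int_X|H|^2$ among its solutions is:
\begin{equation}
\label{energy}
\m{E}(\alpha)=\int_X\int_X|\alpha|^2(x)\,G(x,x')\,|\alpha|^2(x')
=\sum_{n\geq1}\frac{1}{\mu_n}\left(\int_X\varphi_n|\alpha|^2\right)^2 .
\end{equation}
Here $G$ is the Green's function of the Laplacian, with mean zero, and $\varphi_n$ are the orthonormal eigenfunctions with eigenvalues $\mu_n>0$. In M-theory, the last sum describes the exchange of the massive modes of the three-form between gauge fields. This is our reason for considering it, but no physical argument is used below.

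On the heterotic side, only periods enter. Let $\Lambda=H^2(X,\Zee)$ with intersection form $(\,,)$, and let $\lambda_+$ be the self-dual part of $\lambda\in\Lambda$, with $|\lambda_+|^2=(\lambda_+,\lambda_+)$. For $\tau=\tau_1+i\tau_2$ write $q=e^{2\pi i\tau}$ and:
$$h_4(\lambda,\alpha;\tau_2)=(\lambda,\alpha)^4-\frac{3\|\alpha\|^2}{2\pi\tau_2}(\lambda,\alpha)^2+\frac{3\|\alpha\|^4}{16\pi^2\tau_2^2}.$$
The one-loop coupling is the regularized integral over the modular fundamental domain:
\begin{equation}
\label{psi}
\Psi(\alpha)=\int^{\rm reg}_{\m{F}}\frac{d\tau_1d\tau_2}{\tau_2^{1/2}\,\eta(\tau)^{24}}\ \sum_{\lambda\in\Lambda}h_4(\lambda,\alpha;\tau_2)\,q^{-(\lambda,\lambda)/2}\,e^{-2\pi\tau_2|\lambda_+|^2}.
\end{equation}
In section \ref{proof1} we prove:
\begin{teo}
\label{main1}
For every Ricci-flat K\"ahler metric on a K3 surface and every anti-self-dual harmonic two-form $\alpha$:
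$$\sqrt{V}\ \m{E}(\alpha)\ =\ \frac{1}{24\pi}\,\Psi(\alpha).$$
\end{teo}
\noindent Thus the spectral sum (\ref{energy}) of the Yau metric is an explicit function of all $57$ periods. It can also be written without modular forms. We call $\delta\in\Lambda$ a {\bf root} if $(\delta,\delta)=-2$.
\begin{coro}
\label{roots}
Let $\kappa(r)=\frac{1}{12!}\int_0^{4\pi r}t^{12}e^{-t}dt$. Then:
$$\sqrt{V}\ \m{E}(\alpha)\ =\ \frac{1}{24\pi}\sum_{\delta\ {\rm root}}\ \int_0^\infty\kappa(r)\,h_4(\delta,\alpha;r)\,e^{-2\pi r|\delta_+|^2}\frac{dr}{\sqrt r},$$
and the series converges absolutely.
\end{coro}

We turn to $d=2$. Consider a holomorphic one-parameter family of elliptic K3 surfaces:
\begin{equation}
\label{weier}
y^2=x^3+f(t)x+g(t),\qquad \deg f\leq8,\quad\deg g\leq12,
\end{equation}
for which $4f^3+27g^2$ has $24$ distinct roots $t_a\in\Cee$. A dot denotes the derivative in the parameter. The class $Z=[dt\wedge dx/y]$ lies in $L\otimes\Cee$, where $L$ is the orthogonal complement of the fiber and the section, of signature $(2,18)$. For $v\in L\otimes\Cee$ with $(Z,v)=(v,v)=0$, the heterotic five-point coupling is:
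\begin{equation}
\label{yuk}
Y(Z,v)=2\pi\int^{\rm reg}_{\m{F}}\frac{d\tau_1d\tau_2}{\eta(\tau)^{24}}\ \sum_{\lambda\in L}\frac{(\lambda,\bar Z)}{(Z,\bar Z)}\,(\lambda,v_-)^5\,q^{-(\lambda,\lambda)/2}\,e^{-2\pi\tau_2|\lambda_+|^2}.
\end{equation}
Here $\lambda_+$ is the projection on the plane of ${\rm Re}\,Z$ and ${\rm Im}\,Z$, and $v_-$ is the projection on its complement. This is the coupling of \cite{ls} with all Wilson lines turned on. Set:
$$m_a=\frac{8\pi^2}{9}\,\frac{f(t_a)}{g(t_a)} ,$$
which is the square of the period of $dx/y$ on the nodal fiber over $t_a$. Section \ref{proof2} answers the question of Lerche and Stieberger as follows.
\begin{teo}
\label{main2}
One has $(\dot Z,\dot Z)=-\sum_a m_a\dot t_a^{\,2}$. Whenever this quantity vanishes:
$$Y(Z,\dot Z)\ =\ \sum_{1\leq a<b\leq24}m_am_b\,\frac{(\dot t_a-\dot t_b)^5}{t_a-t_b}.$$
\end{teo}
\noindent The values on null vectors determine the trace-free quintic form completely.

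We close with a comment on the method and its antecedents. The main step toward Theorem \ref{main1} is that $\m{E}$, as a function of the periods, satisfies a closed system of linear differential equations. The reason is that the non-local terms in its second variation become local after summing over the three complex structures. For the theta integral, equations of this kind are known as supersymmetric Ward identities \cite{lswy} \cite{bcp}. The two sides also have the same singularities, and a maximum principle then identifies them with no analysis of collapsing metrics. The closest mathematical precedents we know are Pioline's theta lift formula for the Kawazumi-Zhang invariant of genus two curves \cite{pioline}, which also comes from a Laplace equation and boundary behavior, and Yoshikawa's formula for the equivariant analytic torsion of K3 surfaces with involution \cite{yoshikawa}. Gravitational couplings and higher loop amplitudes are not treated here.

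\section{The String Data}
\label{data}
This section sets up the differential system and shows that the heterotic coupling solves it.

\subsection{The Period Domain.}
Let $\m{D}$ be the symmetric space of positive three-planes $P\subset\Lambda\otimes\Ree$, and let $\Gamma=O(\Lambda)$. For a root $\delta$, the planes orthogonal to $\delta$ form a submanifold $\m{D}_\delta$ of codimension three. These submanifolds are locally finite, and $\m{D}^o$ denotes the complement of their union. Locally, $|\delta_+|$ is comparable to the distance to $\m{D}_\delta$.

On $P^\perp$ we use the Euclidean product $\alpha\cdot\beta=-(\alpha,\beta)$, and $\|\alpha\|^2=\alpha\cdot\alpha$. Let $\omega_1,\omega_2,\omega_3$ be an orthonormal basis of $P$ and $\beta\in P^\perp$ a unit vector. Replacing $\omega_i$ by $\omega_i\cosh t+\beta\sinh t$ gives a geodesic in $\m{D}$. Parallel transport along it is given at $t=0$ by:
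\begin{equation}
\label{transport}
\dot\omega_j=\delta_{ij}\,\beta,\qquad\dot\alpha=(\alpha\cdot\beta)\,\omega_i\quad(\alpha\in P^\perp).
\end{equation}
We write $\nabla_{i\beta}$ for the corresponding covariant derivative. The Laplacian of $\m{D}$ is $\nabla^2=\sum_{i,\beta}\nabla_{i\beta}^2$, with $\beta$ running over an orthonormal basis. For polynomials in $\alpha\in P^\perp$, we denote by $\partial_\beta$ the directional derivative and by $\square=\sum_\beta\partial_\beta^2$ the Euclidean Laplacian.

\begin{dfn}
Let $F(\alpha)$ be a quartic form on $P^\perp$ depending smoothly on $P\in\m{D}^o$. We say that $F$ is a {\bf solution} if there is a smooth family of forms $C(\omega,\alpha)$, linear in $\omega\in P$ and quintic in $\alpha$, such that $C_i=C(\omega_i,\cdot)$ satisfy, for all $\beta$:
\begin{align}
\nabla_{i\beta}F&=\partial_\beta C_i,\label{e1}\\
\sum_{i=1}^3\nabla_{i\beta}C_i&=-(\alpha\cdot\beta)F+\|\alpha\|^2\partial_\beta F.\label{e2}
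\end{align}
\end{dfn}
\noindent Applying $\partial_\beta$ to (\ref{e2}) gives, for each unit vector $\beta$:
\begin{equation}
\label{e3}
\sum_{i=1}^3\nabla_{i\beta}^2F=-F+(\alpha\cdot\beta)\partial_\beta F+\|\alpha\|^2\partial_\beta^2F.
\end{equation}
We sum over $\beta$ and use $\square(\|\alpha\|^2p)=(38+4\deg p)p+\|\alpha\|^2\square p$ for homogeneous $p$. With $F_0=\square^2F$, this yields:
\begin{equation}
\label{e4}
\nabla^2F=-15F+\|\alpha\|^2\square F,\qquad\nabla^2F_0=69F_0.
\end{equation}

\subsection{Regularized Theta Integrals.}
Here we treat $\Lambda$ ($d=3$) and $L$ ($d=2$) together. Let $P$ be a positive $d$-plane with orthonormal basis $\omega_i$. For a lattice vector $\lambda$ and $\alpha,\beta\in P^\perp$ put:
$$p_i=(\lambda,\omega_i),\quad z=(\lambda,\alpha),\quad b=(\lambda,\beta),\quad s=\frac{1}{4\pi\tau_2},\quad e=e^{-|\lambda_+|^2/2s}.$$
The Hermite polynomials $h_n=\exp(-\frac{s}{2}\|\alpha\|^2\partial_z^2)\,z^n$ include the $h_4$ of the introduction. They satisfy:
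\begin{equation}
\label{herm}
\partial_\beta h_n=nb\,h_{n-1}-n(n-1)s\,(\alpha\cdot\beta)\,h_{n-2},\qquad
\partial_sh_n=-\tfrac12n(n-1)\|\alpha\|^2h_{n-2}.
\end{equation}
For a polynomial $k$ in $\lambda$ and $s^{\pm1}$ define:
$$\theta[k]=\tau_2^{d/2}\sum_\lambda k\,e\,q^{-(\lambda,\lambda)/2},\qquad
I[k]=\lim_{T\to\infty}\int_{\m{F}\cap\{\tau_2\leq T\}}\frac{\theta[k]}{\eta^{24}}\,\frac{d\tau_1d\tau_2}{\tau_2^2}.$$
Thus $\Psi=I[h_4]$. By \cite[Theorem 4.1]{borcherds}, $\theta[h_n]$ transforms with weight $8+n$ under ${\rm SL}(2,\Zee)$, and $\theta[p_ih_n/s]$ with weight $7+n$.

Write $\eta^{-24}=\sum_{n\geq-1}c(n)q^n$, so that $c(-1)=1$ and $c(n)=e^{O(\sqrt n)}$. The part $\tau_2\leq1$ of the integral is smooth in $P$. The rest equals:
\begin{equation}
\label{tail}
\sum_\lambda c\big((\lambda,\lambda)/2\big)\int_1^\infty k\,e\,\tau_2^{d/2-2}d\tau_2 .
\end{equation}
In all our integrands the term $\lambda=0$ has $k=O(s^2)$ and converges. The other terms have $(\lambda,\lambda)\geq-2$, so $\lambda_+$ vanishes only if $\lambda$ is a root. Near a given plane, once the finitely many roots orthogonal to it are removed, the series converges uniformly with all derivatives. In particular $\Psi$ is smooth on $\m{D}^o$ and $\Gamma$-invariant, and near any $P_0\in\m{D}$:
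\begin{equation}
\label{psising}
\Psi(\alpha)=\sqrt2\sum_{\pm\delta\perp P_0}\frac{(\delta,\alpha)^4}{|\delta_+|}+O(1),
\end{equation}
with one term for each pair of opposite roots.

\begin{lem}
\label{stokes}
If no root is orthogonal to $P$, then for all $\alpha,\beta\in P^\perp\otimes\Cee$:
$$I\left[\frac1s\Big(\big(d-|\lambda_+|^2/s\big)\,b\,h_5+5|\lambda_+|^2(\alpha\cdot\beta)h_4\Big)\right]
+5\,I\Big[(2-d)(\alpha\cdot\beta)h_4+\|\alpha\|^2\partial_\beta h_4\Big]=0.$$
Here $\alpha\cdot\beta$ and $\|\alpha\|^2$ are extended complex bilinearly.
\end{lem}
\begin{proof}
The function $\theta[h_6]/\eta^{24}$ has weight two. By (\ref{herm}):
$$-2i\tau_2^2\,\partial_{\bar\tau}\theta[h_6]=\theta[k],\qquad
k=\frac{1}{8\pi s}\Big(\big(d-|\lambda_+|^2/s\big)h_6+30s\|\alpha\|^2h_4\Big).$$
By Stokes' theorem, $I[k]$ is the limit of the integral of $\theta[h_6]/\eta^{24}$ along the segment $\tau_2=T$. The term $\lambda=0$ is $O(T^{d/2-3})$ and the others decay exponentially, so $I[k]=0$. Now apply $\partial_\beta$ and use (\ref{herm}).
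\end{proof}

\begin{prop}
\label{psisol}
$\Psi$ is a solution, with $C_i=I[-p_ih_5/5s]$.
\end{prop}
\begin{proof}
By (\ref{transport}), $\nabla_{i\beta}p_j=\delta_{ij}b$ and $\nabla_{i\beta}z=(\alpha\cdot\beta)p_i$. Hence:
$$\nabla_{i\beta}(h_4e)=p_i\Big(4(\alpha\cdot\beta)h_3-\frac{b}{s}h_4\Big)e=\partial_\beta\Big(-\frac{p_ih_5}{5s}\Big)e,$$
which gives (\ref{e1}). Similarly:
$$\sum_i\nabla_{i\beta}\Big(-\frac{p_ih_5}{5s}\,e\Big)=-\frac{1}{5s}\Big(\big(3-|\lambda_+|^2/s\big)\,b\,h_5+5|\lambda_+|^2(\alpha\cdot\beta)h_4\Big)e,$$
and (\ref{e2}) is Lemma \ref{stokes} for $d=3$.
\end{proof}

\section{The B-field Energy as a Function of the Periods}
\label{geom}
Multiplying the metric by $c$ multiplies $\m{E}$ by $c^{-1}$. Theorem \ref{main1} is therefore scale invariant, and we normalize $V=1/2$. A hyperk\"ahler triple satisfies $\omega_i\wedge\omega_j=2\delta_{ij}\vol$, so its classes form an orthonormal basis of a plane $P\in\m{D}^o$. The anti-self-dual harmonic forms are identified with $P^\perp$, and $\alpha\cdot\beta=\int_X\langle\alpha,\beta\rangle$.

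By Yau's theorem, the global Torelli theorem and the surjectivity of the period map \cite[Chapter VIII]{bhpv}, every orthonormal basis of every $P\in\m{D}^o$ arises from a marked hyperk\"ahler K3 surface. This surface is unique up to isomorphism and depends smoothly on the basis. A change of basis amounts to a rotation of the triple, possibly with a change of sign of the marking. So $\m{E}$ is a smooth, $\Gamma$-invariant family of quartic forms on $\m{D}^o$.

\subsection{The Variation of the Energy.}
Let $\Delta=d^*d$, and let $G$ also denote the Green's operator on forms. For the complex structure with K\"ahler form $\omega_i$ put $d_i^cv=\iota_{\nabla v}\omega_i$. For a closed form $\gamma$ of type $(1,1)$ define an operator on functions by:
$$(D^i_\gamma v)\,\vol=\gamma\wedge dd^c_iv.$$
Then $D^i_{\omega_i}=-\Delta$, and $\int vD^i_\gamma v'=-\int\gamma\wedge dv\wedge d_i^cv'$ is symmetric in $v$ and $v'$. Anti-self-dual forms have type $(1,1)$ for all three values of $i$.

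\begin{lem}
\label{local}
For anti-self-dual harmonic forms $\alpha,\beta$ and functions $v,v'$:
\begin{align}
\sum_i\int_X(D^i_\alpha v)\,G(D^i_\beta v')&=\int_X\langle\iota_{\nabla v}\alpha,\iota_{\nabla v'}\beta\rangle,\label{loc1}\\
\sum_i\int_Xdd_i^cv'\wedge dv\wedge d_i^cv&=-\int_X|dv|^2\Delta v'-2\int_X\langle dv,dv'\rangle\Delta v.\label{loc2}
\end{align}
\end{lem}
\begin{proof}
The one-form $a=\iota_{\nabla v}\alpha$ is coclosed, because $\alpha$ is coclosed and the Hessian of $v$ is symmetric. Contracting $\alpha\wedge\omega_i=0$ with $\nabla v$ gives $a\wedge\omega_i=-\alpha\wedge d_i^cv$. Taking $d$, we find that the self-dual part of $da$ is:
$$d^+a=-\frac12\sum_i(D^i_\alpha v)\,\omega_i.$$
The same holds for $a'=\iota_{\nabla v'}\beta$. Since $b_1(X)=0$, $G$ commutes with $*$, and $\int da\wedge dGa'=0$, we have:
$$\int\langle a,a'\rangle=\int\langle da,G\,da'\rangle=2\int\langle d^+a,G\,d^+a'\rangle.$$
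The $\omega_i$ are parallel and $|\omega_i|^2=2$, so this is (\ref{loc1}).

For (\ref{loc2}), take at a point the orthonormal frame $e_0=\nabla v/|\nabla v|$, $e_i=I_ie_0$, where $I_i$ are the complex structures. The $i$-th integrand is $|dv|^2$ times the trace of ${\rm Hess}\,v'$ on the plane orthogonal to $e_0$ and $e_i$. The sum over $i$ is therefore $-2|dv|^2\Delta v'-2\,{\rm Hess}\,v'(\nabla v,\nabla v)$. Integration by parts gives:
$$\int{\rm Hess}\,v'(\nabla v,\nabla v)=\int\langle dv,dv'\rangle\Delta v-\frac12\int|dv|^2\Delta v',$$
and (\ref{loc2}) follows.
\end{proof}

\begin{teo}
\label{esol}
$\m{E}$ is a solution, with $C_i(\alpha)=\int_Xu\,D^i_\alpha u$, where $u=G|\alpha|^2$.
\end{teo}
\begin{proof}
Put $w=G\langle\alpha,\beta\rangle$. Since $V=1/2$:
\begin{equation}
\label{uw}
\Delta u=|\alpha|^2-2\|\alpha\|^2,\qquad\Delta w=\langle\alpha,\beta\rangle-2\,\alpha\cdot\beta.
\end{equation}
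Also $\partial_\beta u=2w$, $\m{E}=\int|du|^2$ and $\partial_\beta\m{E}=4\int\langle du,dw\rangle$.

Fix $i$ and drop it from the notation. Along the geodesic in the direction $(i,\beta)$, the complex structure, the holomorphic two-form and the volume form stay fixed, and only the K\"ahler class moves. The form $\dot\omega$ is closed, of type $(1,1)$, and satisfies $\dot\omega\wedge\omega=0$. So it is the harmonic form $\beta$, and $\dot\Delta=-D_\beta$. By (\ref{transport}), $\dot\alpha-(\alpha\cdot\beta)\omega$ is an exact $(1,1)$-form. Differentiating $\alpha\wedge\omega=0$ and comparing with (\ref{uw}) identifies its potential:
$$\dot\alpha=(\alpha\cdot\beta)\,\omega-dd^cw.$$
The derivative of $|\alpha|^2=-\alpha\wedge\alpha/\vol$ is then $2D_\alpha w$, and consequently:
$$\dot u=G(2D_\alpha w+D_\beta u).$$
Differentiating $\m{E}=\int u|\alpha|^2$ we obtain:
$$\dot{\m{E}}=4\int uD_\alpha w+\int uD_\beta u=\partial_\beta C_i,$$
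which is (\ref{e1}). Differentiating $C_i$ along the same geodesic gives:
$$\nabla_{i\beta}C_i=-(\alpha\cdot\beta)\m{E}+\int dd_i^cw\wedge du\wedge d_i^cu+2\int(D^i_\alpha u)\,G(2D^i_\alpha w+D^i_\beta u).$$
We sum over $i$ and apply Lemma \ref{local}. Anti-self-dual forms satisfy, pointwise:
$$\langle\iota_{\nabla u}\alpha,\iota_{\nabla w}\alpha\rangle=\tfrac12|\alpha|^2\langle du,dw\rangle,\qquad
\langle\iota_{\nabla u}\alpha,\iota_{\nabla u}\beta\rangle=\tfrac12\langle\alpha,\beta\rangle|du|^2.$$
Therefore:
$$\sum_i\nabla_{i\beta}C_i=-3(\alpha\cdot\beta)\m{E}+\int|du|^2\big(\langle\alpha,\beta\rangle-\Delta w\big)+2\int\langle du,dw\rangle\big(|\alpha|^2-\Delta u\big).$$
By (\ref{uw}), the right side is $-(\alpha\cdot\beta)\m{E}+\|\alpha\|^2\partial_\beta\m{E}$. This is (\ref{e2}).
\end{proof}

\subsection{The Eguchi-Hanson Singularity.}
We next examine $\m{E}$ near the submanifolds $\m{D}_\delta$, using the following known facts.
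\begin{enumerate}
\item K3 metrics of fixed volume whose periods stay in a compact subset of $\m{D}$ have bounded diameter (\cite{anderson}, \cite[Proposition 6.7]{oo}). They therefore satisfy uniform bounds $\vol\,B(x,r)\geq cr^4$ for $r\leq{\rm diam}\,X$, and $\|v\|_{L^4}\leq C\|dv\|_{L^2}$ for $v$ of mean zero \cite{croke}. Both bounds are scale invariant.
\item A complete hyperk\"ahler four-manifold with Euclidean volume growth and $L^2$ curvature is $\Ree^4$ or ALE \cite{bkn}. In the second case its $H_2$ is an ADE root lattice generated by embedded spheres, and for type $A_1$ it is an Eguchi-Hanson space \cite{kronheimer}.
\item The $L^2$ harmonic two-forms on an Eguchi-Hanson space form a line \cite{hitchin}.
\end{enumerate}
In standard coordinates, with $r\geq a$, the Eguchi-Hanson metric is:
$$\frac{dr^2}{1-a^4/r^4}+\frac{r^2}{4}\Big(\sigma_1^2+\sigma_2^2+(1-a^4/r^4)\sigma_3^2\Big).$$
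Its radial volume element is $\pi^2r^3dr$, and its holomorphic sphere has area $A=\pi a^2$. The harmonic form $\alpha_\infty$ with period $m$ on this sphere is $\pm\frac{ma^2}{4\pi}d(r^{-2}\sigma_3)$. A direct computation gives:
\begin{equation}
\label{eh}
|\alpha_\infty|^2=\frac{2m^2a^4}{\pi^2r^8}=\Delta u_\infty,\qquad u_\infty=\frac{m^2}{4\pi^2r^2},\qquad\int u_\infty|\alpha_\infty|^2=\frac{m^4}{12\pi A}.
\end{equation}

\begin{prop}
\label{bubble}
Let $P_k\in\m{D}^o$ converge to $P\in\m{D}\setminus\m{D}^o$, and let $\alpha_k\in P_k^\perp$ converge to $\alpha$. Let $r_k$ be the minimum of $|\delta_+|$ over all roots, computed at $P_k$.
\begin{enumerate}
\item One has $\m{E}(\alpha_k)=O(1/r_k)$.
\item If $\pm\delta$ are the only roots orthogonal to $P$, then $r_k\,\m{E}(\alpha_k)\to(\delta,\alpha)^4/12\pi$.
\end{enumerate}
\end{prop}
\begin{proof}
We pass to subsequences freely. Let $K_k$ be the maximum of the norm of the curvature, attained at $x_k$. Then $K_k\to\infty$. Otherwise the metrics would converge smoothly to a hyperk\"ahler K3 surface with a root satisfying $\delta_+=0$.

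Multiply the $k$-th metric by $K_k$. From now on norms and distances refer to the rescaled metrics, whose energy is $\m{E}(\alpha_k)/K_k$. They have bounded curvature and are not collapsed, and $\int|{\rm Rm}|^2$ is constant by the Gauss-Bonnet formula. So along any sequence of base points they converge smoothly to $\Ree^4$ or to an ALE space. The limit $N$ at $x_k$ is not flat.

A $(-2)$-sphere in any such limit gives roots of $\Lambda$ with $|\delta_+|=O(1/K_k)$. These roots lie in a bounded set, so they may be taken independent of $k$, and they are orthogonal to $P$. In particular $K_k=O(1/r_k)$.

Put $\rho_k=|\alpha_k|^2$ and $u_k=G\rho_k$. The $L^1$ norm of $\rho_k$ is scale invariant, hence bounded. By elliptic estimates on unit balls, $\rho_k$ is bounded in $L^\infty$, and so in $L^{4/3}$. We have:
$$\|du_k\|_{L^2}^2=\int u_k\rho_k\leq\|u_k\|_{L^4}\|\rho_k\|_{L^{4/3}}\leq C\|du_k\|_{L^2}.$$
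Thus the rescaled energy and $\|u_k\|_{L^4}$ are bounded. This proves the first statement.

Under the hypothesis of the second, every $(-2)$-sphere in a limit has class $\pm\delta$. So $N$ is an Eguchi-Hanson space, and $K_kr_k$ tends to the area $A$ of its sphere. The forms $\alpha_k$ converge on compact sets to the $L^2$ harmonic form $\alpha_\infty$ with $m=\pm(\delta,\alpha)$.

We claim that $\rho_k(y_k)\to0$ whenever ${\rm dist}(x_k,y_k)\to\infty$. If not, the limit at $y_k$ carries a non-zero $L^2$ harmonic form, so it is not $\Ree^4$. It then yields a second sphere of class $\pm\delta$, disjoint from the first. This contradicts $(\delta,\delta)\neq0$.

By the claim and the $L^1$ bound, the $L^{4/3}$ norm of $\rho_k$ outside $B(x_k,R)$ is arbitrarily small for large $R$ and $k$. The mean of $\rho_k$ tends to zero. Hence $u_k$ converges on compact sets to an $L^4$ solution of $\Delta u=|\alpha_\infty|^2$. A harmonic function in $L^4(N)$ vanishes, so this solution is $u_\infty$. It follows that $\int u_k\rho_k\to\int u_\infty|\alpha_\infty|^2$, and (\ref{eh}) completes the proof.
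\end{proof}

\section{Proof of Theorem \ref{main1}.}
\label{proof1}
With $V=1/2$, we must show that:
$$F=\m{E}-\frac{1}{12\sqrt2\,\pi}\Psi$$
vanishes. By Proposition \ref{psisol} and Theorem \ref{esol}, $F$ is a $\Gamma$-invariant solution. We shall extend $F$ to $\m{D}$, bound its growth, and then apply the maximum principle to its trace.

\subsection{Removing the Singularities.}
\begin{lem}
$F$ extends smoothly to $\m{D}$.
\end{lem}
\begin{proof}
By (\ref{psising}) and Proposition \ref{bubble}, locally $F=O(1/\min|\delta_+|)$. The $\m{D}_\delta$ have codimension three, so $F$ is locally in $L^2$. We show that the elliptic system (\ref{e4}) holds on $\m{D}$ in the sense of distributions. Cutting off a test section within distance $\epsilon$ of a submanifold produces an error of at most $C\epsilon^{-2}\int|F|$, where the integral is over the $\epsilon$-neighborhood.

Near a point lying on only one $\m{D}_\delta$ the leading singularities cancel, so $F=o(1/|\delta_+|)$. The error is then $o(\epsilon^{-2}\epsilon^{-1}\epsilon^3)=o(1)$. The remaining points lie on a locally finite union of submanifolds of codimension six. There the error is $O(\epsilon^{-2}\epsilon^{3})$ by the Cauchy-Schwarz inequality. Elliptic regularity finishes the proof.
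\end{proof}
\noindent By continuity, (\ref{e3}) now holds on all of $\m{D}$.

\subsection{A Koecher Principle.}
The next argument plays the role that pseudoconcavity plays for holomorphic automorphic forms \cite{ag}. Let $\nu=45/2$ and consider the Eisenstein series:
$$E(P)=\sum_{\lambda\neq0,\ (\lambda,\lambda)=0}|\lambda_+|^{-\nu}.$$
On isotropic vectors the Euclidean norm $|\lambda|_P=(2|\lambda_+|^2-(\lambda,\lambda))^{1/2}$ equals $\sqrt2|\lambda_+|$. Since $\nu>22$, the series converges locally uniformly with its derivatives. For a unit vector $\beta$:
\begin{equation}
\label{eis}
\sum_i\nabla_{i\beta}^2|\lambda_+|^{-\nu}=\nu(\nu-1)(\lambda,\beta)^2|\lambda_+|^{-\nu-2}-\nu|\lambda_+|^{-\nu}.
\end{equation}
For isotropic $\lambda$ one has $\sum_\beta(\lambda,\beta)^2=|\lambda_+|^2$. Hence:
\begin{equation}
\label{eis2}
\nabla^2E=\nu(\nu-20)E=\tfrac{225}{4}E.
\end{equation}

Call $\lambda\in\Lambda$ {\bf short} if $|\lambda|_P<1$. Since $|(\lambda,\mu)|\leq|\lambda|_P|\mu|_P$, the short vectors span an isotropic subspace, of dimension at most three.
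\begin{lem}
\label{cusp}
The sets $\{E\leq c\}$ are compact modulo $\Gamma$. There is a constant $E_0$ such that, if $E(P)>E_0$ and $\beta\in P^\perp$ is a unit vector orthogonal to all short vectors, then $\sum_i\nabla_{i\beta}^2E\leq-22E$ at $P$.
\end{lem}
\begin{proof}
Let $\ell(P)$ be the least norm of a non-zero lattice vector. By Mahler's criterion, the sets $\{\ell\geq\epsilon\}$ are compact modulo $\Gamma$. If $\ell<1$ then $E\geq\ell^{-\nu}$. This proves the first statement and shows that $\ell\to0$ as $E\to\infty$.

For $\ell<1$ there are $O(\ell^{-3})$ short vectors, by a packing argument in their span. So any ball of diameter less than one contains $O(\ell^{-3})$ lattice points, and a ball of radius $R\geq1$ contains $O(R^{22}\ell^{-3})$. The vectors which are not short therefore contribute $O(\ell^{-3})=o(E)$ to $E$. Only these contribute to the first term in (\ref{eis}), and $(\lambda,\beta)^2\leq|\lambda_+|^2$. Thus $\sum_i\nabla_{i\beta}^2E\leq-\nu E+o(E)$.
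\end{proof}

\begin{prop}
\label{growth}
One has $|F(\alpha)|\leq CE^{2/3}$ for all $P\in\m{D}$ and all unit vectors $\alpha\in P^\perp$.
\end{prop}
\begin{proof}
Choose a smooth, non-negative, non-decreasing function $\chi_0$ which grows so fast that, for every $\epsilon>0$, the function $|F(\alpha)|e^{-\epsilon\chi_0(\log E)}$ tends to zero as $E\to\infty$, uniformly in the unit vector $\alpha$. Put $\chi(t)=\frac23t+\epsilon\chi_0(t)$. Then $|F(\alpha)|e^{-\chi(\log E)}$ attains its maximum at some pair $(P,\alpha)$. Changing the sign of $F$ if necessary, we may assume $F(\alpha)>0$. We claim that $E(P)\leq E_0$.

Suppose not. Choose a unit vector $\beta\in P^\perp$ which is orthogonal to $\alpha$ and to the short vectors, and which satisfies $\nabla_{i\beta}E=0$ for $i=1,2,3$. These are at most seven linear conditions in a space of dimension $19$.

The trigonometric polynomial $F(\alpha\cos t+\beta\sin t)$ has degree at most four, and its modulus is greatest at $t=0$. Its second derivative there is $\partial_\beta^2F(\alpha)-4F(\alpha)$. By Bernstein's inequality this is at least $-16F(\alpha)$. So (\ref{e3}) gives:
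$$\sum_i\nabla_{i\beta}^2F(\alpha)\geq-13F(\alpha).$$
Along the three geodesics $(i,\beta)$ the first derivatives of $E$ vanish at $P$. Those of $F(\alpha)$ vanish too, since we are at a maximum. By Lemma \ref{cusp}:
$$0\ \geq\ \sum_i\nabla_{i\beta}^2\Big(\log F(\alpha)-\chi(\log E)\Big)\ \geq\ -13+22\chi'\ \geq\ -13+\frac{44}{3},$$
a contradiction.

Hence $|F(\alpha)|e^{-\chi(\log E)}$ is bounded everywhere by the maximum of $|F|E^{-2/3}$ over $\{E\leq E_0\}$. Now let $\epsilon\to0$.
\end{proof}

\subsection{B-field Energy = Heterotic Coupling.}
By Proposition \ref{growth}, the function $F_0/E$ tends to zero at infinity on $\Gamma\backslash\m{D}$. Suppose it has a positive maximum $c$. At the maximum point, $F_0-cE$ has a maximum equal to zero, whereas (\ref{e4}) and (\ref{eis2}) give:
$$\nabla^2(F_0-cE)=\big(69-\tfrac{225}{4}\big)\,cE>0.$$
This is impossible. The same applies to $-F_0$, so $\square^2F=F_0=0$.

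It remains to recover $F$ from its trace. On $\m{D}^o$, equation (\ref{e1}) shows that the linear form $\square^2C_i$ has zero gradient, so it vanishes. Applying $\square^2$ to (\ref{e2}) gives $(92-4)\,\partial_\beta\square F=0$ for all $\beta$, so $\square F=0$. Then (\ref{e1}) gives $\square C_i=0$. Applying $\square$ to (\ref{e2}) gives $(50-2)\,\partial_\beta F=0$. Therefore $F=0$, and Theorem \ref{main1} is proved. \qed

\section{Proof of Theorem \ref{main2}.}
\label{proof2}
Again we show that the two sides have the same poles and that their difference must vanish. Let:
$$\m{A}=\{Z\in L\otimes\Cee\ \vert\ (Z,Z)=0,\ (Z,\bar Z)>0\},$$
and let $\m{A}^o$ be the complement in $\m{A}$ of the root hyperplanes $\delta^\perp$. The tangent space at $Z$ is $Z^\perp$. Let $\m{N}$ be the complex manifold of pairs $(Z,v)$ with $Z\in\m{A}$, $(Z,v)=(v,v)=0$ and $v\notin\Cee Z$.

We use standard consequences of the Torelli theorem and of the theory of Weierstrass models (\cite{bhpv}, \cite{miranda}, \cite{cm}). Near each point of $\m{A}$ there are data $(f_Z,g_Z)$, holomorphic in $Z$, whose resolved surface has period $Z$. Any family (\ref{weier}) is locally obtained from these by the period map and a holomorphically varying element of ${\rm SL}(2,\Cee)$ acting on $t$. The Weierstrass surface is smooth exactly when $Z\in\m{A}^o$. Off a proper analytic subset of $\delta^\perp$, it has one fiber of type $I_2$ and $22$ of type $I_1$. We always choose $t$ so that the fiber at infinity is smooth.

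\subsection{The Heterotic Side.}
\begin{lem}
\label{yhol}
$Y$ is $O(L)$-invariant and holomorphic over $\m{A}^o$. Near a point lying on only one hyperplane $\delta^\perp$, the difference $Y-(\delta,v)^5/(\delta,Z)$ is holomorphic.
\end{lem}
\begin{proof}
We have $v_-=v-(v,\bar Z)Z/(Z,\bar Z)$ and $|\lambda_+|^2=2|(\lambda,Z)|^2/(Z,\bar Z)$. The vector $v_-$ is null, so $h_n=z^n$ for $\alpha=v_-$. In the notation of section \ref{data}:
$$Y=I\left[\frac{(\lambda,\bar Z)\,z^5}{2s\,(Z,\bar Z)}\right].$$
This expression is holomorphic in $v$, unchanged by $v\mapsto v+cZ$, and homogeneous of degree zero in $\bar Z$. So it suffices to differentiate with respect to $\bar Z$ in a direction $\beta\in P^\perp\otimes\Cee$, at a point where $(Z,\bar Z)=1$ and $v=v_-$. The derivative of $z$ is $(v\cdot\beta)(\lambda,Z)$, and that of $Y$ is:
$$I\left[\frac{1}{4s}\Big(\big(2-|\lambda_+|^2/s\big)\,b\,z^5+5|\lambda_+|^2(v\cdot\beta)z^4\Big)\right].$$
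It vanishes by Lemma \ref{stokes} with $d=2$.

The terms $\lambda=\pm\delta$ of (\ref{tail}) add up to $(\delta,v_-)^5e^{-2\pi|\delta_+|^2}/(\delta,Z)$. This differs from $(\delta,v)^5/(\delta,Z)$ by a bounded function, and Riemann's extension theorem applies.
\end{proof}

The following is an instance of the vanishing of vector-valued orthogonal modular forms of small weight (see \cite{ma}). We include a proof.
\begin{lem}
\label{vanish}
Let $\Phi$ be an $O(L)$-invariant holomorphic function on $\m{N}$, unchanged by $v\mapsto v+cZ$, and homogeneous of degree $n$ in $v$ and of degree $-k$ in $Z$. If $n>k$, then $\Phi=0$.
\end{lem}
\begin{proof}
For $(Z,v)\in\m{N}$, the real and imaginary parts of $Z$ and $v$ span a subspace of signature $(2,2)$. The quadratic space $L\otimes\mathbb{Q}_2$ is split, so it contains an anisotropic subspace of dimension four. By weak approximation in the Grassmannian, the anisotropic rational subspaces $M$ of signature $(2,2)$ are dense among all real subspaces of that signature. It suffices to treat $Z,v\in M\otimes\Cee$ for such an $M$.

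Identify $M\otimes\Ree$ with $\Ree^2\otimes\Ree^2$. Up to scale, $Z=(z_1,1)\otimes(z_2,1)$ with $z_1,z_2$ non-real. Up to scale and modulo $Z$, the null vector $v$ is $\partial Z/\partial z_1$ or $\partial Z/\partial z_2$, say the former. Then $\phi(z_1,z_2)=\Phi(Z,\partial Z/\partial z_1)$ is a holomorphic automorphic form of weights $(k+n,k-n)$ for an arithmetic subgroup of ${\rm SL}(2,\Ree)^2$. This subgroup is cocompact because $M$ is anisotropic. So the function:
$$|\phi|^2\,|{\rm Im}\,z_1|^{k+n}\,|{\rm Im}\,z_2|^{k-n}$$
attains its maximum. Since $k<n$, its logarithm is strictly subharmonic in $z_2$ wherever $\phi\neq0$. Hence $\phi=0$.
\end{proof}

\subsection{The Singular Fibers.}
Write $\xi_a=\dot t_a$ and set:
$$Q=\sum_am_a\xi_a^2,\qquad R=\sum_{a<b}m_am_b\frac{(\xi_a-\xi_b)^5}{t_a-t_b}.$$
These are polynomials in $(\dot f,\dot g)$ whose coefficients are rational functions of $(f,g)$.

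\begin{lem}
\label{inv}
$Q$ is unchanged when the family is transformed by an element of ${\rm SL}(2,\Cee)$ depending on the parameter. If $Q=0$, the same is true of $R$.
\end{lem}
\begin{proof}
Let $D=4f^3+27g^2$, and let a prime denote $d/dt$. At a root of $D$:
$$\frac fg\,D'=27(2fg'-3f'g),\qquad\frac fg\,\dot D=27(2f\dot g-3\dot fg),\qquad\xi=-\frac{\dot D}{D'}.$$
The two polynomials in parentheses have degrees at most $18$ and $20$. Divide them by $D$, multiply by $t^k$, and apply the residue theorem. The moments $M_{jk}=\sum_am_a\xi_a^jt_a^k$ then satisfy:
\begin{equation}
\label{mom}
M_{0k}=0\quad(0\leq k\leq4),\qquad M_{1k}=0\quad(0\leq k\leq2).
\end{equation}

A constant element of ${\rm SL}(2,\Cee)$ with denominator $ct+d$ multiplies $m_a$ by $(ct_a+d)^4$ and $\xi_a$ by $(ct_a+d)^{-2}$. Dependence on the parameter adds a quadratic polynomial $c_0+c_1t_a+c_2t_a^2$ to $\xi_a$. The first operation preserves $Q$ term by term, and the second preserves it by (\ref{mom}).

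Affine changes of $t$ preserve $R$ term by term. The infinitesimal variations of $R$ under the remaining generator $t^2\partial_t$ and under the second operation are, respectively:
$$\frac52\sum_{a,b}m_am_b(\xi_a-\xi_b)^4(\xi_a+\xi_b),\qquad
\frac52\sum_{a,b}m_am_b(\xi_a-\xi_b)^4\big(c_1+c_2(t_a+t_b)\big).$$
The first is a combination of products $M_{i0}M_{j0}$ with $i+j=5$. The second is a combination of $M_{i0}M_{j0}$ and $M_{i1}M_{j0}$ with $i+j=4$. Each product has a factor which vanishes by (\ref{mom}) or by $M_{20}=Q=0$.
\end{proof}

\begin{lem}
\label{cuspidal}
$Q$ and $R$ are regular at every $(f,g)$ for which the Weierstrass surface is smooth.
\end{lem}
\begin{proof}
On this locus, roots of $D$ collide only at cuspidal fibers, that is, along the irreducible hypersurface where $f$ and $g$ have a common root. It is enough to prove boundedness near a general point of that hypersurface. There $g$ has a simple zero $t_*$, and exactly two roots $t_1,t_2$ of $D$ are close to it.

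Using $g$ as a local coordinate on the $t$-line, write $f=\phi(g)$. The value $\phi(0)$ is a local equation for the hypersurface, and we put $\phi(0)=-\sigma^2$. A fiber is singular when $(f,g)=(-3x^2,2x^3)$ for some $x$, and then $m=-4\pi^2/3x$. The equation $-3x^2=\phi(2x^3)$ has a solution $x=\sigma\cdot{\rm unit}$, holomorphic in $\sigma$ and the other local coordinates. Hence:
$$t_1=t_*+\sigma^3\cdot{\rm unit},\qquad m_1=\sigma^{-1}\cdot{\rm unit},$$
and $t_2$, $m_2$ are obtained by $\sigma\mapsto-\sigma$. Since $\sigma\dot\sigma$ is holomorphic, $\xi_1=\dot t_*+\sigma\cdot{\rm holomorphic}$.

The term $(a,b)=(1,2)$ of $R$ is thus $O(\sigma^{-2}\sigma^5\sigma^{-3})=O(1)$. All other terms of $Q$ and $R$ involving $t_1$ or $t_2$ occur in pairs $\big(k(\sigma)-k(-\sigma)\big)/\sigma$ with $k$ holomorphic. These are bounded too.
\end{proof}

We now regard $Q$ and $R$ as forms in $v=\dot Z$, by means of the local data $(f_Z,g_Z)$.
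\begin{lem}
\label{nodal}
Near a general point of $\delta^\perp$, the forms $Q$ and $R-(\delta,v)^5/(\delta,Z)$ are holomorphic.
\end{lem}
\begin{proof}
Let $t_1,t_2$ be the two roots which meet at the $I_2$ fiber, and let $\varpi(t)$ be the period of $dx/y$ over the vanishing circle. It is holomorphic and non-zero near these roots, and $\varpi(t_a)^2=m_a$ for $a=1,2$. The vanishing circles over the segment from $t_2$ to $t_1$ sweep out a sphere of class $\pm\delta$. With a suitable labeling:
\begin{equation}
\label{period}
(\delta,Z)=\int_{t_2}^{t_1}\varpi(t)\,dt=(t_1-t_2)\,\varpi_0 .
\end{equation}
The average $\varpi_0$ is symmetric in $t_1,t_2$, so it is a holomorphic unit in $Z$. Hence $t_1-t_2$, and then all the $t_a$ and $m_a$, are holomorphic in $Z$. Therefore $Q$ is holomorphic, and the only singular term of $R$ is the one with $(a,b)=(1,2)$. Modulo $(\delta,Z)$ we have $m_1m_2=\varpi_0^4$ and $(\delta,v)=(\xi_1-\xi_2)\varpi_0$. This gives the stated polar part.
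\end{proof}

\subsection{Heterotic Coupling = Fiber Coupling.}
By Lemmas \ref{inv}, \ref{cuspidal} and \ref{nodal}, $Q$ is an $O(L)$-invariant holomorphic quadratic form on the tangent bundle of $\m{A}$, outside a subset of codimension two. It extends to $\m{A}$ by Hartogs' theorem.

The substitution $(f,g)\mapsto(c^{-4}f,c^{-6}g)$ fixes the $t_a$, multiplies $Z$ by $c$, and multiplies $m_a$ by $c^2$. Letting $c$ depend on the parameter, we see that $Q$ and $R$ are unchanged when a multiple of $Z$ is added to $v$. We also see that their degrees in $Z$, for fixed $v$, are $0$ and $-1$. Lemma \ref{vanish} with $(n,k)=(2,0)$ shows that $Q$ vanishes on null vectors. So $Q=\phi(Z)\,(v,v)$, where $\phi$ is a holomorphic modular form of weight zero. By the Koecher principle, $\phi$ is constant.

To find the constant, take a curve of Weierstrass data which crosses the $I_2$ locus transversally at a general point, and parametrize it by $\sigma^2$. The change $\sigma\mapsto-\sigma$ exchanges $t_1$ and $t_2$ and fixes the other roots. By the Picard-Lefschetz formula it reflects $Z$ in $\delta$. At $\sigma=0$ we therefore have $\dot Z\in\Cee\delta$, $\xi_2=-\xi_1\neq0$, and $\xi_a=0$ for $a>2$. By (\ref{period}):
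$$(\dot Z,\dot Z)=-\tfrac12(\delta,\dot Z)^2=-2m_1\xi_1^2=-Q.$$
Thus $\phi=-1$, which is the first statement of the theorem.

Since $Q=0$ on $\m{N}$, Lemmas \ref{inv} and \ref{cuspidal} show that $R$ is a well-defined, $O(L)$-invariant holomorphic function on the part of $\m{N}$ over $\m{A}^o$. By Lemmas \ref{yhol} and \ref{nodal} and Hartogs' theorem, $Y-R$ extends holomorphically to $\m{N}$. It vanishes by Lemma \ref{vanish} with $(n,k)=(5,1)$. For $v\in\Cee Z$ both sides are zero. This proves Theorem \ref{main2}. \qed

\section{Appendix: The Sum over Roots.}
We deduce Corollary \ref{roots} from Theorem \ref{main1} by unfolding. Let $\Gamma_\infty\subset{\rm PSL}(2,\Zee)$ be the group of translations. The Poincar\'e series of weight $-12$:
$$\sum_{\gamma\in\Gamma_\infty\backslash{\rm PSL}(2,\Zee)}\big(\kappa(\tau_2)\,q^{-1}\big)\Big\vert_{-12}\,\gamma$$
converges absolutely. It is a harmonic Maass form with principal part $q^{-1}$, and the obstruction to its holomorphy is a cusp form of weight $14$ \cite[Chapter 1]{bruinier}. There are no such cusp forms, so the series equals $\eta^{-24}$.

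The invariant function $\tau_2^6\,|\theta[h_4]|$ is $O(\tau_2^{11/2})$ on $\m{F}$. Hence $\theta[h_4]=O(\tau_2^{-23/2})$ as $\tau_2\to0$, uniformly in $\tau_1$. Since $\kappa(\tau_2)=O(\tau_2^{13})$, the function $\kappa(\tau_2)q^{-1}\theta[h_4]\,\tau_2^{-2}$ is absolutely integrable on $\{|\tau_1|\leq\frac12,\ \tau_2\leq1\}$. We may therefore unfold:
$$\Psi(\alpha)=\lim_{T\to\infty}\int_0^T\int_{-1/2}^{1/2}\kappa(\tau_2)\,q^{-1}\,\theta[h_4]\ \frac{d\tau_1\,d\tau_2}{\tau_2^2}.$$
The integral over $\tau_1$ keeps exactly the vectors with $(\lambda,\lambda)=-2$. For a root $\delta$ with large norm, the integral of the absolute value of the corresponding term is $O(|\delta|_P^{-23})$. This is summable over a lattice of rank $22$. So the sum and the integral can be exchanged, and Corollary \ref{roots} follows. \qed

\begin{thebibliography}{99}
\bibitem{anderson} M. Anderson. The $L^2$ structure of moduli spaces of Einstein metrics on 4-manifolds. {\em Geom. Funct. Anal.} 2 (1992).
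\bibitem{ag} A. Andreotti and H. Grauert. Algebraische K\"orper von automorphen Funktionen. {\em Nachr. Akad. Wiss. G\"ottingen} (1961).
\bibitem{bkn} S. Bando, A. Kasue and H. Nakajima. On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth. {\em Invent. Math.} 97 (1989).
\bibitem{bhpv} W. Barth, K. Hulek, C. Peters and A. Van de Ven. {\em Compact Complex Surfaces}. Second edition, Springer, 2004.
\bibitem{borcherds} R. Borcherds. Automorphic forms with singularities on Grassmannians. {\em Invent. Math.} 132 (1998).
\bibitem{bcp} G. Bossard, C. Cosnier-Horeau and B. Pioline. Four-derivative couplings and BPS dyons in heterotic CHL orbifolds. arXiv:1702.01926.
\bibitem{bruinier} J. H. Bruinier. {\em Borcherds Products on $O(2,l)$ and Chern Classes of Heegner Divisors}. Lecture Notes in Math. 1780, Springer, 2002.
\bibitem{clingher} A. Clingher. Heterotic string data and theta functions. arXiv preprint, 2001.
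\bibitem{chm} A. Clingher, T. Hill and A. Malmendier. The duality between F-theory and the heterotic string in $D=8$ with two Wilson lines. arXiv:2205.08100.
\bibitem{cm} A. Clingher and J. Morgan. Mathematics underlying the F-theory/heterotic string duality in eight dimensions. {\em Comm. Math. Phys.} 254 (2005).
\bibitem{croke} C. Croke. Some isoperimetric inequalities and eigenvalue estimates. {\em Ann. Sci. \'Ecole Norm. Sup.} 13 (1980).
\bibitem{flxy} J. Fu, J. Liu, Y. Xiao and S.-T. Yau. Explicit Ricci-flat metrics on Kummer K3 surfaces. arXiv:2610.11077.
\bibitem{hitchin} N. Hitchin. $L^2$-cohomology of hyperk\"ahler quotients. {\em Comm. Math. Phys.} 211 (2000).
\bibitem{kop} E. Kiritsis, N. Obers and B. Pioline. Heterotic/type II triality and instantons on $K_3$. arXiv:hep-th/0001083.
\bibitem{kronheimer} P. Kronheimer. A Torelli-type theorem for gravitational instantons. {\em J. Differential Geom.} 29 (1989).
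\bibitem{ls} W. Lerche and S. Stieberger. Prepotential, mirror map and F-theory on K3. arXiv:hep-th/9804176.
\bibitem{lsw} W. Lerche, S. Stieberger and N. Warner. Quartic gauge couplings from K3 geometry. arXiv:hep-th/9811228.
\bibitem{lswy} Y.-H. Lin, S.-H. Shao, Y. Wang and X. Yin. Supersymmetry constraints and string theory on K3. arXiv:1508.07305.
\bibitem{ma} S. Ma. Vector-valued orthogonal modular forms. arXiv preprint, 2022.
\bibitem{miranda} R. Miranda. The moduli of Weierstrass fibrations over $\mathbb{P}^1$. {\em Math. Ann.} 255 (1981).
\bibitem{narain} K. S. Narain. New heterotic string theories in uncompactified dimensions $<10$. {\em Phys. Lett. B} 169 (1986).
\bibitem{oo} Y. Odaka and Y. Oshima. {\em Collapsing K3 Surfaces, Tropical Geometry and Moduli Compactifications of Satake, Morgan-Shalen Type}. MSJ Memoirs 40, 2021.
\bibitem{pioline} B. Pioline. A theta lift representation for the Kawazumi-Zhang and Faltings invariants of genus-two Riemann surfaces. arXiv:1504.04182.
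\bibitem{sakai} K. Sakai. F-theory on K3 surfaces and orthogonal modular forms. arXiv:2609.10669.
\bibitem{vafa} C. Vafa. Evidence for F-theory. {\em Nucl. Phys. B} 469 (1996).
\bibitem{witten} E. Witten. String theory dynamics in various dimensions. {\em Nucl. Phys. B} 443 (1995).
\bibitem{yoshikawa} K.-I. Yoshikawa. K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space. {\em Invent. Math.} 156 (2004).
\end{thebibliography}

\end{document}
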